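\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lm}[dfn]{Lemma}
\newtheorem{crl}[dfn]{Corollary}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{qst}[dfn]{Question}
\numberwithin{equation}{section}

\renewcommand{\refname}{Bibliography}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{Convex surfaces and convex optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d$ be a convex polyhedral Euclidean metric on the sphere. We show that the polytope realizing $d$, which exists by a theorem of Alexandrov, is the unique solution of an explicit convex optimization problem written in terms of the intrinsic distances and the curvatures. The same extremal property singles out the boundary of an arbitrary convex body, in any dimension, among all its $1$-Lipschitz images in all Euclidean spaces. It follows that a convex polytope is determined by its edge graph, its edge lengths and its exterior angles at the vertices. We also obtain a short proof of Pogorelov's rigidity theorem. The main step is to prove that the squared Wasserstein distance from a fixed measure to a Gaussian measure is a convex function of the covariance matrix.
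\end{abstract}

\section{Introduction}

\subsection{Theorems of Alexandrov and Pogorelov}

The boundary of a convex body in $\R^3$ has an \emph{intrinsic metric}, given by the lengths of shortest paths in the boundary. Suppose that this metric is all we know. How can we find the body?

Call a metric on $S^2$ \emph{convex polyhedral} if it is flat away from finitely many cone points $v_1,\dots,v_n$, all of cone angle less than $2\pi$. The \emph{curvature} $\kappa_i$ of $v_i$ is $2\pi$ minus its cone angle, and $\sum\kappa_i=4\pi$. The following two theorems, see~\cite{AleP} and~\cite{Pog}, say that our question is well posed.

\begin{thm}[Alexandrov]\label{alex}
Every convex polyhedral metric on $S^2$ is the intrinsic metric of the boundary of a convex polytope in $\R^3$, possibly degenerate to a doubly covered polygon. The polytope is unique up to isometry.
\end{thm}

\begin{thm}[Pogorelov]\label{pog}
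Every intrinsic isometry between the boundaries of two convex bodies in $\R^3$ extends to an isometry of $\R^3$.
\end{thm}

Here a \emph{convex body} is a compact convex set with non-empty interior. The smooth counterpart of Theorem~\ref{alex} is the Weyl problem, see~\cite{Nir}.

Neither theorem tells how to find the body. Blaschke and Herglotz~\cite{BH} suggested extending the metric to the ball and looking for critical points of the total scalar curvature. Polyhedral versions of this idea were carried out by Volkov (see the supplement to~\cite{AleP}) and by Bobenko and Izmestiev~\cite{BI}. For several relatives of Theorem~\ref{alex} the resulting discrete Hilbert--Einstein functional is concave, and the realization problem becomes one of convex optimization. This is so for convex caps~\cite{IzmC}, hyperbolic cusps~\cite{FI}, ideal polyhedra~\cite{Spr}, and ideal Fuchsian polyhedra, treated by Prosanov in the paper~\cite{Pro}, which was our starting point.

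For closed surfaces in $\R^3$ the Hessian of this functional is indefinite. To our knowledge, no convex formulation has been available in this original case. We give one, using a different functional and different variables.

\subsection{A convex program for Alexandrov's theorem}

Let $\mu$ be a Borel probability measure on a compact metric space $T$ and let $y:T\to\R^N$ be continuous. Define
\begin{equation}\label{defF}
F_\mu(y):=\max\ \E\la g,y(\tau)\ra ,
\end{equation}
where the maximum is taken over all pairs of random variables $(g,\tau)$ such that $g$ is a standard Gaussian vector in $\R^N$ and $\tau$ has law $\mu$. This functional goes back to Fernique~\cite{Fer}. It is not changed by composing $y$ with an isometric embedding $\R^N\to\R^{N'}$, so it depends only on the squared distances
$$D_y(\tau,\tau'):=|y(\tau)-y(\tau')|^2 .$$
The functions $D_y$, for all $N$ and $y$, form a convex cone. Indeed,
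\begin{equation}\label{yt}
D_{y_t}=(1-t)D_{y_0}+tD_{y_1}\qquad\text{for}\qquad y_t:=\big(\sqrt{1-t}\,y_0,\ \sqrt t\,y_1\big).
\end{equation}

For $T=\{1,\dots,n\}$ we denote this cone by $\mathcal E_n$. It consists of the symmetric matrices $D$ with zero diagonal such that $\sum D_{il}\lambda_i\lambda_l\le0$ whenever $\sum\lambda_i=0$. In this case, by Lemma~\ref{basic} below,
$$F_\mu(D)=\min_{c\in\R^n}\Big(\E\max_i\,(X_i+c_i)-\sum_i\mu_ic_i\Big),$$
where $X$ is any centered Gaussian vector with $\E(X_i-X_l)^2=D_{il}$.

\begin{thm}\label{program}
Let $d$ be a convex polyhedral metric on $S^2$ and put $\mu_i:=\kappa_i/4\pi$. The function $F_\mu$ is strictly concave on the compact convex set
$$\mathcal D:=\{D\in\mathcal E_n:\ D_{il}\le d(v_i,v_l)^2\ \text{ for all } i,l\}.$$
Its maximum is attained exactly at the matrix of squared distances between the vertices of the convex polytope realizing $d$.
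\end{thm}

The problem contains no constraint on the dimension and no information about the edges of the polytope. The optimal configuration turns out to lie in $\R^3$ and to be in convex position. The optimal value is $(2\pi)^{-3/2}\sum_e l_e\theta_e$, where $l_e$ and $\theta_e$ are the lengths and the exterior dihedral angles of the edges. Up to the constant, this is the value of the discrete Hilbert--Einstein functional on the polytope.

\subsection{Short maps of convex surfaces}

Theorem~\ref{program} is a case of a statement that holds in all dimensions and without any regularity. Let $K\subset\R^m$ be a compact convex set and let $h_K$ be its support function. For almost every $g$ the linear function $\la g,\cdot\ra$ attains its maximum over $K$ at the single point $\nabla h_K(g)$. The \emph{curvature measure} $\mu_K$ is the law of this point for a standard Gaussian vector $g$. The number $w(K):=\E\,h_K(g)$ is the \emph{Gaussian width} of $K$, a constant multiple of the mean width. For the inclusion $\iota$ it is immediate from~\eqref{defF} that
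\begin{equation}\label{width}
F_{\mu_K}(\iota)=w(K).
\end{equation}
The curvature measure of a polytope sits at the vertices, and its masses are called the \emph{exterior angles}.

\begin{thm}\label{polytope}
Let $P\subset\R^m$ be a convex polytope with vertices $x_1,\dots,x_n$ and exterior angles $\mu_1,\dots,\mu_n$. Let $y_1,\dots,y_n\in\R^N$ be any points such that $|y_i-y_l|\le|x_i-x_l|$ for every edge $x_ix_l$ of $P$. Then $$F_\mu(y)\le w(P),$$ with equality if and only if the configurations $x$ and $y$ are congruent.
\end{thm}

\begin{crl}\label{cauchy}
Let $P$ and $Q$ be convex polytopes, not assumed to have the same dimension or combinatorial type. An isomorphism between their edge graphs that preserves the edge lengths and the exterior angles is induced by a congruence.
\end{crl}

For $3$-polytopes this strengthens the theorem of Cauchy. The faces need not be assumed congruent: it is enough to know the edge lengths and the sum of the face angles at each vertex.

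A map from the boundary of a convex body to $\R^N$ is called \emph{short} if it is $1$-Lipschitz for the intrinsic metric. Note that a short map may lengthen chords.

\begin{thm}\label{body}
Let $K\subset\R^m$, $m\ge2$, be a convex body and let $y:\partial K\to\R^N$ be short. Then
$$F_{\mu_K}(y)\le w(K),$$
with equality if and only if $y$ is the restriction of an isometric embedding $\R^m\to\R^N$.
\end{thm}

For $m=3$ the measure $4\pi\mu_K$ is the intrinsic curvature of $\partial K$. This is Alexandrov's form of the theorem of Gauss~\cite[Chapter V]{AleI}. Hence every convex surface, and in particular the solution of the Weyl problem, is the unique maximizer of a concave functional over a convex set, both defined intrinsically. Theorem~\ref{pog} follows at once, see Subsection~\ref{secbody}.

\subsection{Transport to Gaussian measures}

Let $\nu$ be a compactly supported probability measure on $\R^N$ and let $\Sigma$ be a positive semidefinite matrix. Put
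$$M(\nu,\Sigma):=\max\ \E\la X,Z\ra ,$$
where $X$ has the centered Gaussian law $\gamma_\Sigma$ with covariance $\Sigma$, and $Z$ has law $\nu$. This is related to the quadratic Wasserstein distance by
\begin{equation}\label{W2}
W_2^2(\nu,\gamma_\Sigma)=\int|z|^2d\nu+\tr\Sigma-2M(\nu,\Sigma).
\end{equation}
All the results above rest on the next theorem.

\begin{thm}\label{concave}
The function $\Sigma\mapsto M(\nu,\Sigma)$ is concave. If $\supp\nu$ is not contained in an affine hyperplane, then it is strictly concave on the cone of positive definite matrices.
\end{thm}

\subsection{Related work and perspectives}

The closest earlier result that we know is due to Winter~\cite{Win}. Using a spectral theorem of Izmestiev~\cite{IzmS}, he showed that a polytope maximizes a weighted variance among all configurations whose edges are not longer. His weights are the Wachspress coordinates of an interior point, so they depend on the position of the surface in space. In Theorem~\ref{polytope} the objective is nonlinear, but for $m=3$ the weights are intrinsic, which is what makes Theorem~\ref{program} possible. If \emph{all} distances are contracted, then the decrease of the Gaussian width is the classical inequality of Sudakov and Fernique; see~\cite{Alx} for a geometric proof.

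Our proof of concavity uses a Brascamp--Lieb inequality with a matrix weight. Such inequalities, and the corresponding version of Pr\'ekopa's theorem, are due to Raufi~\cite{Rau} and Cordero-Erausquin~\cite{CE}. Our weight is the Fubini--Study metric in logarithmic coordinates, whose Nakano semipositivity is classical. Thus the inequality $q(v,v)\ge0$ of Lemma~\ref{poincare} is an instance of their theory. We prove it here because we need the remainder term. Related inequalities for partitions of Gaussian space appear in the work on multi-bubbles by Milman and Neeman~\cite{MN} and by Milman and Xu~\cite{MX}. We have not seen Theorem~\ref{concave}, or any application of this circle of ideas to isometric embeddings, in the literature.

We now say what is not proved here. The existence part of Theorem~\ref{alex} is used in Theorem~\ref{program} and is not reproved. We also give no bound on the running time. The path-following method of~\cite{BI} is known to be pseudopolynomial~\cite{KPD}, and it would be interesting to know whether convexity leads to a polynomial algorithm.

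Our theorems are Euclidean. In hyperbolic geometry Theorem~\ref{pog} has been used to prove rigidity results related to discrete uniformization~\cite{LLR}, and Dular and Schlenker~\cite{DS} have recently shown that a convex cocompact manifold is determined by the boundary metric of its convex core. We do not know a convex formulation of the latter problem, or of the problem on ideal quasifuchsian polyhedra posed in~\cite{Pro}.

Finally, $F_\mu(y)$ never exceeds the Gaussian width of the convex hull of the image of $y$. This suggests a stronger form of Theorem~\ref{body}, which we leave open.

\begin{qst}
Is it true that $w(\conv y(\partial K))\le w(K)$ for every short map $y:\partial K\to\R^N$?
\end{qst}

\subsection{Overview of the paper}

In Section~\ref{GT} we collect the facts on $M$ that we need and introduce a smooth approximation $M_\beta$. Section~\ref{CC} is devoted to Theorem~\ref{concave}. The second derivative of $M_\beta$ is expressed through the deficit in a Poincar\'e inequality, which we prove in Subsection~\ref{secpoin}. In Subsection~\ref{secstrict} we show that this deficit cannot disappear in the limit. In Section~\ref{VA} we check that a convex polytope satisfies the first order condition for a maximum of $F_\mu$ and deduce the geometric theorems.

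\section{Gaussian transport}\label{GT}

\subsection{Basic properties}

\begin{lm}\label{basic}
(i) The number $M(\nu,\Sigma)$ is not changed by translations of $\nu$ and is equal to $M((\Sigma^{1/2})_*\nu,I)$. If $\nu$ is concentrated on a linear subspace $L$, then $M(\nu,\Sigma)$ can be computed in $L$, with $\Sigma$ replaced by its restriction to $L$ as a quadratic form.

(ii) For measures supported in a fixed ball, $M$ is jointly continuous in $\Sigma$ and in $\nu$ with the weak topology.

(iii) If $\nu=\sum_{i=1}^n\mu_i\delta_{z_i}$ with all $\mu_i>0$, and $X$ has law $\gamma_\Sigma$, then
$$M(\nu,\Sigma)=\min_{c\in\R^n}\Big(\E\max_i\big(\la z_i,X\ra+c_i\big)-\sum_i\mu_ic_i\Big).$$
\end{lm}

\begin{proof}
Part (i) holds because $\E X=0$ and because a coupling of the images of two measures under measurable maps lifts to a coupling of the measures themselves. Part (ii) follows from~\eqref{W2} and the continuity of $W_2$. Part (iii) is the Kantorovich duality. See~\cite[Chapters 1 and 7]{Vil} for these facts.
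\end{proof}

The same lifting of couplings shows that $F_\mu(y)=M(y_*\mu,I)$. Theorem~\ref{concave} will be used in the following form.

\begin{crl}\label{kernel}
Let $y_0$, $y_1$ be continuous maps from $T$ to Euclidean spaces and let $y_t$ be given by~\eqref{yt}. Then $t\mapsto F_\mu(y_t)$ is concave on $[0,1]$. It is strictly concave unless $D_{y_0}=D_{y_1}$ on $\supp\mu\times\supp\mu$.
\end{crl}

\begin{proof}
Let $\nu:=(y_0,y_1)_*\mu$ and let $\Sigma_t$ be the block diagonal matrix with blocks $(1-t)I$ and $tI$. By Lemma~\ref{basic}, $F_\mu(y_t)=M(\nu,\Sigma_t)$, and this is continuous in $t$. Translate $\nu$ so that the affine hull of its support is a linear subspace $L$. For $0<t<1$ the restriction of $\Sigma_t$ to $L$ is positive definite. It is an affine function of $t$, and if it is constant, then $D_{y_0}=D_{y_1}$ on $\supp\mu\times\supp\mu$. It remains to apply Theorem~\ref{concave} in $L$.
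\end{proof}

We will also use a standard fact on convex functions~\cite[Theorems 24.5 and 25.5]{Roc}: if convex functions on $\R^N$ converge pointwise to a finite limit, then their gradients converge almost everywhere.

\subsection{The regularized functional}\label{reg}

Fix points $z_1,\dots,z_n\in\R^N$, $n\ge2$, positive masses $\mu_i$ with sum $1$, and a number $\beta>0$. Let $\nu=\sum\mu_i\delta_{z_i}$. We write $z\xi\in\R^n$ for the vector with entries $\la z_i,\xi\ra$. Define
$$f(c):=\frac1\beta\log\sum_ie^{\beta c_i},\qquad \Psi(c,\Sigma):=\int f(c+z\xi)\,d\gamma_\Sigma(\xi),$$
$$M_\beta(\Sigma):=\min_{c\in\R^n}\Big(\Psi(c,\Sigma)-\sum_i\mu_ic_i\Big).$$
Since $0\le f(c)-\max c_i\le\beta^{-1}\log n$, we have
\begin{equation}\label{approx}
0\le M_\beta(\Sigma)-M(\nu,\Sigma)\le\beta^{-1}\log n .
\end{equation}

The function under the minimum is well defined on $H:=\R^n/\R(1,\dots,1)$, and its Hessian on $H$ is positive definite. By Jensen's inequality it is at least $\max c_i-\sum\mu_ic_i$, hence it is proper on $H$. So the minimizer is unique in $H$. By the implicit function theorem $M_\beta$ is smooth on the cone of positive definite matrices. As $f$ is Lipschitz, $M_\beta$ is continuous on the closed cone. Note that
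\begin{equation}\label{change}
M_\beta(\Sigma+tU)\text{ for the points }z_i\ =\ M_\beta(I+t\Sigma^{-1/2}U\Sigma^{-1/2})\text{ for the points }\Sigma^{1/2}z_i .
\end{equation}
Therefore it is enough to compute derivatives at $\Sigma=I$.

\subsection{The potential}\label{pot}

From now until the end of Section~\ref{CC} the symbol $\E$ means integration over $\xi\in\R^N$ with respect to $\gamma_I$. Indices $i,l$ refer to points, and indices $j,k$ to coordinates in $\R^N$. Let $c$ be a minimizer for $\Sigma=I$ and put
$$\varphi(\xi):=f(c+z\xi),\qquad p_i(\xi):=\exp\beta\big(\la z_i,\xi\ra+c_i-\varphi(\xi)\big).$$
Adding a constant to $c$, we arrange that $\varphi(0)=0$. The numbers $p_i(\xi)$ are positive and have sum $1$. The minimality of $c$ means that $\E\,p_i=\mu_i$.

For a family $v=(v_1,\dots,v_n)$ of numbers or vectors we write
$$\hat v:=\sum_ip_iv_i,\qquad \bar v_i:=v_i-\hat v ,$$
and for families of numbers we put $\Cov(u,v):=\sum_ip_i\bar u_i\bar v_i$. All these depend on $\xi$. Let $z^j$ be the family of the $j$-th coordinates of the points $z_i$. Direct differentiation gives
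\begin{equation}\label{der}
\nabla\varphi=\hat z,\qquad \partial_jp_i=\beta p_i\bar z_i^j,\qquad A_{jk}:=\partial_j\partial_k\varphi=\beta\Cov(z^j,z^k).
\end{equation}
Thus $\varphi$ is convex and $|\nabla\varphi|\le\max|z_i|$. For fixed $\beta$ its higher derivatives are bounded too, so that we can freely integrate by parts. In particular, for every polynomial $\rho$ on $\R^N$,
\begin{equation}\label{trA}
\E[\rho\tr A]=\E\la\nabla\varphi,\rho\,\xi-\nabla\rho\ra\le C(\rho)\max|z_i| .
\end{equation}
It is important that this bound does not depend on $n$, $\mu$ or $\beta$.

\section{Concavity}\label{CC}

\subsection{The second derivative}

We keep the notation of Subsection~\ref{pot}. For each $\xi$ the form $\Cov$ is a scalar product on $H$.

\begin{dfn}
A \emph{section} is a smooth map $v:\R^N\to H$. For two sections we put $(u,v):=\beta\,\E\Cov(u,v)$ and $\|v\|^2:=(v,v)$.
\end{dfn}

An $N$-tuple of sections $a=(a^1,\dots,a^N)$ is the same as a family of vector fields $a_i$ on $\R^N$, taken modulo a common one. For such tuples we put $(a,b):=\sum_j(a^j,b^j)$. An example is $\nabla v=(\partial_1v,\dots,\partial_Nv)$.

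The constant sections form a finite-dimensional subspace. Let $v^\perp$ be the component of $v$ orthogonal to it. On the sections with finite $\|v\|$ and $\|\nabla v\|$ we consider the bilinear form
$$q(u,v):=(\nabla u,\nabla v)-(u^\perp,v^\perp).$$
For a tuple $a$ we also define the non-negative function
$$R(a):=\frac12\sum_{i,l}p_ip_l\big(\la\bar z_i,\bar a_l\ra+\la\bar z_l,\bar a_i\ra\big)^2 .$$

\begin{lm}\label{second}
Let $U$ be a symmetric matrix and let $s$ be the section $s_i(\xi):=\la z_i,U\xi\ra$. Then
$$\frac{d^2}{dt^2}\Big|_{t=0}M_\beta(I+tU)=-\frac14\,q(s,s).$$
\end{lm}

\begin{proof}
Put $\Theta(t,c'):=\E f\big(c'+z(I+tU)^{1/2}\xi\big)-\sum\mu_ic'_i$. Then $M_\beta(I+tU)$ is the minimum of $\Theta(t,\cdot)$. Since this minimum is non-degenerate on $H$, its second derivative at $t=0$ equals the minimum over $b\in H$ of the second derivative of $\Theta(t,c-tb/2)$. We have
$$(I+tU)^{1/2}=I+\tfrac t2U-\tfrac{t^2}8U^2+O(t^3).$$
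At the point $c+z\xi$ the gradient of $f$ is $p$ and the Hessian of $f$ is $\beta\Cov$. Hence the derivative in question is
$$\frac14\min_b\|s-b\|^2-\frac14\E\la\nabla\varphi,U^2\xi\ra=\frac14\|s^\perp\|^2-\frac14\E\tr(UAU).$$
Finally, $\partial_js=(Uz)^j$, so $\E\tr(UAU)=\|\nabla s\|^2$ by~\eqref{der}.
\end{proof}

In Subsection~\ref{secpoin} we prove

\begin{lm}\label{poincare}
We have $q(v,v)\ge0$. More precisely, for each $\delta>0$ there is a compactly supported tuple $a$ such that
$$\|\nabla v-a\|^2+\beta^3\,\E R(a)\le q(v,v)+\delta .$$
\end{lm}

In Subsection~\ref{secstrict} we prove

\begin{lm}\label{strict}
Let $\nu_r$ be finitely supported probability measures in a fixed ball of $\R^N$, converging weakly to a measure $\nu$ whose support is not contained in an affine hyperplane. Let $\beta_r\to\infty$, and let $U_r\to U_\infty$ be symmetric matrices. Suppose that the numbers $q(s,s)$ computed for $\nu_r,\beta_r,U_r$ tend to zero. Then $U_\infty=0$.
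\end{lm}

\begin{proof}[Proof of Theorem~\ref{concave}]
By Lemmas~\ref{second} and~\ref{poincare} and by~\eqref{change}, the function $M_\beta$ is concave. Choose measures $\nu_r\to\nu$ in a fixed ball, where $\nu_r$ has $n_r\ge2$ atoms, and put $\beta_r:=r\log n_r$. By~\eqref{approx} and Lemma~\ref{basic}, the functions $M_{\beta_r}$ of these measures converge pointwise to $M(\nu,\cdot)$. So the latter is concave.

Now let $\supp\nu$ span $\R^N$ affinely, and suppose that $M(\nu,\cdot)$ is affine on a segment $\Sigma_t=\Sigma+tU$, $t\in[0,1]$, of positive definite matrices. The smooth functions $\phi_r(t):=M_{\beta_r}(\Sigma_t)$ satisfy $\phi_r(0)-2\phi_r(1/2)+\phi_r(1)\to0$. Hence $\phi_r''(t_r)\to0$ for some $t_r\in[0,1]$, and we may assume that $t_r\to t$. By~\eqref{change} and Lemma~\ref{second}, Lemma~\ref{strict} applies to the measures $(\Sigma_{t_r}^{1/2})_*\nu_r$ and the matrices $\Sigma_{t_r}^{-1/2}U\Sigma_{t_r}^{-1/2}$. It gives $U=0$.
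\end{proof}

\subsection{The proof of Lemma~\ref{poincare}}\label{secpoin}

Define operators on sections by $(T_jv)_i:=\beta\bar z^j_i\bar v_i$. By~\eqref{der},
$$\partial_j\Cov(u,v)=\Cov(\partial_ju,v)+\Cov(u,\partial_jv)+\Cov(T_ju,v).$$
Therefore the formal adjoint of $\partial_j$ is $\partial_j^*=\xi_j-\partial_j-T_j$. Put $\mathcal L:=\sum_j\partial_j^*\partial_j$.

\begin{prop}\label{bochner}
For a compactly supported section $u$ we have
$$\|\mathcal Lu\|^2\ge\|\nabla u\|^2+\beta^3\,\E R(\nabla u).$$
\end{prop}

\begin{proof}
By~\eqref{der}, $\partial_k\bar v=\overline{\partial_kv}-\beta\Cov(z^k,v)$ for every section $v$. Applying this also to $v=z^j$, we find the commutator
$$(\partial_k\partial_j^*-\partial_j^*\partial_k)v=\delta_{jk}v+\beta^2\Cov(z^j,z^k)\,v+\beta^2\Cov(z^k,v)\,z^j .$$
Let $a=\nabla u$. Expanding the square in the definition of $R$ gives
$$R(a)=\sum_{j,k}\Big(\Cov(z^j,z^k)\Cov(a^j,a^k)+\Cov(z^k,a^j)\Cov(z^j,a^k)\Big).$$
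Hence
$$\|\mathcal Lu\|^2=\sum_{j,k}(\partial_k\partial_j^*a^j,a^k)=\sum_{j,k}(\partial_ka^j,\partial_ja^k)+\|a\|^2+\beta^3\,\E R(a).$$
The first term on the right is non-negative, because $\partial_ka^j=\partial_ja^k$.
\end{proof}

\begin{prop}\label{dense}
The sections $\mathcal Lu$ with compactly supported $u$ are dense in the orthogonal complement of the constant sections.
\end{prop}

\begin{proof}
They clearly belong to this complement. Let $v$ be a measurable map to $H$ with $\|v\|<\infty$ that is orthogonal to all of them. The operator $\mathcal L$ is formally self-adjoint, has smooth coefficients, and its principal part is $-\Delta$. So $v$ is smooth and $\mathcal Lv=0$. For a compactly supported function $\zeta$ we get
$$0=(\nabla v,\nabla(\zeta^2v))=\|\nabla(\zeta v)\|^2-\big\|\,|\nabla\zeta|\,v\big\|^2 .$$
Choose $\zeta$ equal to $1$ on a large ball and with uniformly small gradient. It follows that $\nabla v=0$, so $v$ is constant.
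\end{proof}

Now we can prove Lemma~\ref{poincare}. For a compactly supported $u$ and $a=\nabla u$ we have $(\nabla v,a)=(v^\perp,\mathcal Lu)$. By Proposition~\ref{bochner},
$$\|\nabla v-a\|^2+\beta^3\,\E R(a)\le\|\nabla v\|^2-2(v^\perp,\mathcal Lu)+\|\mathcal Lu\|^2=q(v,v)+\|\mathcal Lu-v^\perp\|^2 .$$
By Proposition~\ref{dense}, the last term can be made arbitrarily small. \qed

\subsection{The proof of Lemma~\ref{strict}}\label{secstrict}

We drop the index $r$ until we pass to the limit, and put $\e:=q(s,s)$. We may assume that $\e\le1\le\beta$. The letter $C$ denotes constants that do not depend on $r$. Let
$$\Delta_U:=\sum_{j,k}U_{jk}\,\partial_j\partial_k,\qquad\text{so that}\qquad\Delta_U\varphi=\tr(UA).$$
The plan is to show that both $\varphi$ and the Lipschitz functions of $\nabla\varphi$ are almost annihilated by $\Delta_U$, and then to test one of these equations against the other.

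\begin{prop}\label{step1}
$\E\big[(1+|\xi|^2)\,|\tr(UA)|\big]\le C\e^{1/2}$.
\end{prop}

\begin{proof}
Take $a$ from Lemma~\ref{poincare} for $v=s$, and put $b:=\nabla s-a$. Since $\partial_js=(Uz)^j$, we have
$$\tr(UA)=\beta\sum_j\Cov(z^j,b^j)+\beta\sum_j\Cov(z^j,a^j).$$
The first sum is at most $(\tr A)^{1/2}\big(\beta\sum_j\Cov(b^j,b^j)\big)^{1/2}$ in absolute value.

To bound the second, consider the symmetric $n\times n$ matrix with entries
$$\sqrt{p_ip_l}\,\big(\la\bar z_i,\bar a_l\ra+\la\bar z_l,\bar a_i\ra\big).$$
Its rank is at most $2N$, its trace is $2\sum_j\Cov(z^j,a^j)$, and the sum of the squares of its entries is $2R(a)$. Hence $\big(\sum_j\Cov(z^j,a^j)\big)^2\le NR(a)$.

Put $\rho:=1+|\xi|^2$. By the Cauchy--Schwarz inequality and~\eqref{trA},
$$\E\big[\rho\,|\tr(UA)|\big]\le\big(\E[\rho^2\tr A]\big)^{1/2}\|b\|+\big(\E\rho^2\big)^{1/2}\big(N\beta^2\,\E R(a)\big)^{1/2}\le C(\e+\delta)^{1/2}.$$
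Now let $\delta\to0$.
\end{proof}

\begin{prop}\label{step2}
Let $\psi\in\R^n$ satisfy $|\psi_i-\psi_l|\le C|z_i-z_l|$, and let $\eta$ be a smooth compactly supported function with $|\eta|+|\nabla\eta|\le C$. Then
$$\big|\E[\eta\,\Delta_U\hat\psi]\big|\le C\e^{1/4}.$$
\end{prop}

\begin{proof}
First we estimate the constant section $s^0:=s-s^\perp$. We have
$$\|s^0\|^2=\|s\|^2-\|s^\perp\|^2=\e+\|s\|^2-\|\nabla s\|^2 .$$
Gaussian integration by parts gives
$$\|s\|^2-\|\nabla s\|^2=\E\la AU\xi,U\xi\ra-\E\tr(UAU)=\E\,\Delta_U^2\varphi=\E\big[(\la U\xi,\xi\ra-\tr U)\tr(UA)\big].$$
So $\|s^0\|\le C\e^{1/4}$ by Proposition~\ref{step1}.

The sections $\partial_js=(Uz)^j$ are constant. Therefore
$$\mathcal Ls=\sum_j(\xi_j-T_j)(Uz)^j=s-\sigma,\qquad\text{where}\quad\sigma_i:=\beta\la U\bar z_i,\bar z_i\ra .$$
For a compactly supported section $v$ this gives
$$q(s,v)=(\mathcal Ls-s^\perp,v)=(s^0,v)-(\sigma,v).$$
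By Lemma~\ref{poincare} the form $q$ is non-negative, so $|q(s,v)|\le\e^{1/2}\|\nabla v\|$. Hence
$$|(\sigma,v)|\le C\e^{1/4}\big(\|v\|+\|\nabla v\|\big).$$

Take $v:=\eta\psi$. Differentiating $\hat\psi$ twice by~\eqref{der}, we get $\Delta_U\hat\psi=\beta\Cov(\sigma,\psi)$. Thus $(\sigma,v)=\E[\eta\,\Delta_U\hat\psi]$. Moreover,
$$\beta\Cov(\psi,\psi)=\beta\sum_{i<l}p_ip_l(\psi_i-\psi_l)^2\le C\tr A ,$$
so $\|v\|$ and $\|\nabla v\|$ are bounded by~\eqref{trA}.
\end{proof}

Now we can prove Lemma~\ref{strict}. The potentials $\varphi=\varphi_r$ are convex, uniformly Lipschitz and vanish at $0$. Passing to a subsequence, we assume that they converge locally uniformly to a convex function $\varphi_\infty$. Then $\nabla\varphi_r\to\nabla\varphi_\infty$ almost everywhere.

Choose $\xi$ according to $\gamma_I$, and then an index $i$ according to $p(\xi)$. The point $z_i$ has law $\nu_r$, and its mean squared distance from $\nabla\varphi_r(\xi)$ is $\beta^{-1}\E\tr A$, which tends to zero. Hence
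\begin{equation}\label{push}
(\nabla\varphi_\infty)_*\gamma_I=\nu .
\end{equation}

Fix a point $z_0$ in the interior of $\conv\supp\nu$ and put $\Phi(\xi):=\varphi(\xi)-\la z_0,\xi\ra$. The limit function $\Phi_\infty$ has bounded sublevel sets. Indeed, otherwise it would be non-increasing in some direction $e\ne0$. Then $\la\nabla\varphi_\infty-z_0,e\ra\le0$ almost everywhere, which contradicts~\eqref{push} and the choice of $z_0$. By convexity, for each $h\in\R$ the sets $\{\Phi_r\le h\}$ lie in a fixed ball $B$ for all large $r$.

Let $\chi$ be a smooth function on $\R$ with $\chi=0$ on $[h,+\infty)$ and $\chi''>0$ on $(-\infty,h)$. Put
$$\omega:=\chi(\Phi),\qquad Q(z):=\la U(z-z_0),z-z_0\ra,\qquad\psi_i:=Q(z_i).$$
Then $\omega$ is supported in $B$, and
$$\Delta_U\omega=\chi''(\Phi)\,Q(\nabla\varphi)+\chi'(\Phi)\tr(UA),\qquad\hat\psi=Q(\nabla\varphi)+\beta^{-1}\tr(UA).$$
Apply Proposition~\ref{step2} to $\psi$ and to the ratio $\eta$ of $\omega$ to the Gaussian density. Integrating by parts with respect to the Lebesgue measure, we obtain
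$$\Big|\int\hat\psi\,\Delta_U\omega\;d\xi\Big|=\Big|\int\omega\,\Delta_U\hat\psi\;d\xi\Big|\le C\e^{1/4}.$$
The functions $\hat\psi$, $Q(\nabla\varphi)$, $\chi'(\Phi)$ and $\chi''(\Phi)$ are uniformly bounded on $B$. Together with Proposition~\ref{step1}, this gives
$$\int\chi''(\Phi)\,Q(\nabla\varphi)^2\,d\xi\le C\e^{1/4}+C\int_B|\tr(UA)|\,d\xi\le C\e^{1/4}.$$

Let $r\to\infty$. We see that $\la U_\infty(\nabla\varphi_\infty-z_0),\nabla\varphi_\infty-z_0\ra=0$ almost everywhere on $\{\Phi_\infty<h\}$. Since $h$ is arbitrary, \eqref{push} implies
$$\la U_\infty(z-z_0),z-z_0\ra=0\qquad\text{for all }z\in\supp\nu .$$
For a fixed $z$ this holds for all $z_0$ in an open set. Therefore $U_\infty=0$. \qed

\section{The variational approach}\label{VA}

\subsection{Polytopes}

\begin{proof}[Proof of Theorem~\ref{polytope}]
We may assume that $n\ge2$. Let $g$ be a standard Gaussian vector in $\R^m$. For $\beta>0$ put
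$$p_i(g):=\frac{e^{\beta\la x_i,g\ra}}{\sum_le^{\beta\la x_l,g\ra}},\qquad\mu_i^\beta:=\E\,p_i(g).$$
Then $\mu^\beta\to\mu$ as $\beta\to\infty$. Consider the functions $\Psi$ and $M_\beta$ of Subsection~\ref{reg} for the points $z_i=(x_i,y_i)\in\R^{m+N}$ and the masses $\mu_i^\beta$. Let $\Sigma_t$ be the block diagonal matrix with blocks $(1-t)I_m$ and $tI_N$.

By definition $M_\beta(\Sigma_t)\le\Psi(0,\Sigma_t)$. For $t=0$ this is an equality, because the gradient of the convex function $\Psi(\cdot,\Sigma_0)$ at $0$ is $\mu^\beta$. Since $M_\beta$ is concave,
$$M_\beta(\Sigma_1)-M_\beta(\Sigma_0)\le\frac{M_\beta(\Sigma_t)-M_\beta(\Sigma_0)}t\le\frac{\Psi(0,\Sigma_t)-\Psi(0,\Sigma_0)}t .$$
The derivative of a Gaussian average with respect to the covariance is half the average of the Hessian. The Hessian of $\xi\mapsto f(z\xi)$ at $(g,0)$ is $\beta\sum_{i<l}p_ip_l\,(z_i-z_l)\otimes(z_i-z_l)$. Letting $t\to0$, we get
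\begin{equation}\label{tangent}
M_\beta(\Sigma_1)-M_\beta(\Sigma_0)\le\frac12\sum_{i<l}\beta\,\E[p_ip_l]\,\big(|y_i-y_l|^2-|x_i-x_l|^2\big).
\end{equation}

The terms corresponding to the edges of $P$ are non-positive. Suppose that $x_ix_l$ is not an edge. Then its midpoint $o$ lies in the relative interior of a face of dimension at least two, possibly $P$ itself. So $P$ contains a two-dimensional disc of some radius $\varrho>0$ centered at $o$. If $\Pi$ is the orthogonal projection onto the direction of this disc, then $h_P(g)\ge\la o,g\ra+\varrho\,|\Pi g|$. Hence
$$p_ip_l\le\exp\big(2\beta(\la o,g\ra-h_P(g))\big)\le\exp\big(-2\beta\varrho\,|\Pi g|\big).$$
As $\Pi g$ is a two-dimensional Gaussian vector, $\E[p_ip_l]=O(\beta^{-2})$.

Thus the right-hand side of~\eqref{tangent} is at most $O(\beta^{-1})$. By~\eqref{approx} and Lemma~\ref{basic}, the left-hand side tends to $F_\mu(y)-F_\mu(x)$ as $\beta\to\infty$. In view of~\eqref{width}, this proves that $F_\mu(y)\le w(P)$.

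Assume that equality holds. The configurations $(\sqrt{1-t}\,x,\sqrt t\,y)$ satisfy the hypothesis of the theorem, so their values of $F_\mu$ are at most $w(P)$. This function of $t$ is concave and equals $w(P)$ at both ends, hence it is constant. By Corollary~\ref{kernel}, $D_x=D_y$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{program}]
Strict concavity follows from Corollary~\ref{kernel}, since all $\mu_i$ are positive. Let $P$ be a polytope realizing $d$. Its vertices $x_i$ correspond to the points $v_i$. The normal cone at $x_i$ has solid angle $\kappa_i$, also when $P$ is a polygon. So the exterior angles of $P$ are the numbers $\mu_i$.

A chord is not longer than any path with the same ends, so $D_x\in\mathcal D$. An edge of $P$ is itself a path in the surface, so $d(v_i,v_l)=|x_i-x_l|$ for every edge $x_ix_l$. Therefore Theorem~\ref{polytope} applies to every element of $\mathcal D$ and shows that $D_x$ is the only maximizer.
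\end{proof}

\begin{proof}[Proof of Corollary~\ref{cauchy}]
Let $x_i$ and $y_i$ be corresponding vertices of $P$ and $Q$, and let $\mu_i$ be their common exterior angles. By~\eqref{width} and Theorem~\ref{polytope}, $w(Q)=F_\mu(y)\le w(P)$. By symmetry equality holds, so $x$ and $y$ are congruent.
\end{proof}

\subsection{General convex surfaces}\label{secbody}

\begin{proof}[Proof of Theorem~\ref{body}]
Let $P_r\supset K$ be polytopes converging to $K$, and let ${\rm pr}$ be the nearest point projection onto $K$. It is $1$-Lipschitz and sends each edge of $P_r$ into $\partial K$. So the images of the vertices of $P_r$ under $y\circ{\rm pr}$ satisfy the hypothesis of Theorem~\ref{polytope}. Thus
$$F_{\mu_{P_r}}(y\circ{\rm pr})\le w(P_r).$$
Since $\nabla h_{P_r}\to\nabla h_K$ almost everywhere, the measures $(y\circ{\rm pr})_*\mu_{P_r}$ converge weakly to $y_*\mu_K$. By Lemma~\ref{basic}, $F_{\mu_K}(y)\le w(K)$.

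Assume that equality holds. All the maps $(\sqrt{1-t}\,\iota,\sqrt t\,y)$ are short. As in the proof of Theorem~\ref{polytope}, Corollary~\ref{kernel} shows that $y$ preserves the Euclidean distances on $\supp\mu_K$. If a point $x$ is the only maximizer of $\la u,\cdot\ra$ on $K$, then $\nabla h_K(g)\to x$ as $g\to u$, so $x\in\supp\mu_K$. Such points are dense among the extreme points of $K$, by the theorem of Straszewicz~\cite[Theorem 18.6]{Roc}. Hence on the extreme points $y$ coincides with an isometric embedding $J:\R^m\to\R^N$.

Any $x\in\partial K$ is a convex combination $\sum\lambda_ie_i$ of extreme points lying in one supporting hyperplane. The segments $xe_i$ are contained in $\partial K$, so $|y(x)-J(e_i)|\le|x-e_i|$. On the other hand,
$$\sum_i\lambda_i|y(x)-J(e_i)|^2=|y(x)-J(x)|^2+\sum_i\lambda_i|x-e_i|^2 .$$
Therefore $y(x)=J(x)$. The converse follows from~\eqref{width}.
\end{proof}

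\begin{proof}[Proof of Theorem~\ref{pog}]
Let $y:\partial K\to\partial K'$ be an intrinsic isometry. As a map to $\R^3$ it is short, and $y_*\mu_K=\mu_{K'}$ because the curvature measure is intrinsic. By~\eqref{width} and Theorem~\ref{body},
$$w(K')=F_{\mu_K}(y)\le w(K).$$
The map $y^{-1}$ gives the opposite inequality. So equality holds in Theorem~\ref{body}, and $y$ extends to an isometry of $\R^3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alx} R.~Alexander. Lipschitzian mappings and total mean curvature of polyhedral surfaces. I. \emph{Trans. Amer. Math. Soc.}, 288:661--678, 1985.

\bibitem{AleP} A.~D. Alexandrov. \emph{Convex polyhedra}. Springer, 2005.

\bibitem{AleI} A.~D. Alexandrov. \emph{Selected works, Part II: Intrinsic geometry of convex surfaces}. Chapman \& Hall/CRC, 2006.

\bibitem{BH} W.~Blaschke and G.~Herglotz. \"Uber die Verwirklichung einer geschlossenen Fl\"ache mit vorgeschriebenem Bogenelement im Euklidischen Raum. \emph{Sitzungsber. Bayer. Akad. Wiss.}, 229--230, 1937.

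\bibitem{BI} A.~I. Bobenko and I.~Izmestiev. Alexandrov's theorem, weighted Delaunay triangulations, and mixed volumes. \emph{Ann. Inst. Fourier}, 58:447--505, 2008.

\bibitem{CE} D.~Cordero-Erausquin. On matrix-valued log-concavity and related Pr\'ekopa and Brascamp--Lieb inequalities. \emph{Adv. Math.}, 351:96--116, 2019.

\bibitem{DS} B.~Dular and J.-M. Schlenker. Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core. arXiv:2612.00396, 2026.

\bibitem{Fer} X.~Fernique. \'Evaluations de processus gaussiens compos\'es. In \emph{Probability in Banach spaces}, Lecture Notes in Math. 526, 67--83. Springer, 1976.

\bibitem{FI} F.~Fillastre and I.~Izmestiev. Hyperbolic cusps with convex polyhedral boundary. \emph{Geom. Topol.}, 13:457--492, 2009.

\bibitem{IzmC} I.~Izmestiev. A variational proof of Alexandrov's convex cap theorem. \emph{Discrete Comput. Geom.}, 40:561--585, 2008.

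\bibitem{IzmS} I.~Izmestiev. The Colin de Verdi\`ere number and graphs of polytopes. \emph{Israel J. Math.}, 178:427--444, 2010.

\bibitem{KPD} D.~Kane, G.~N. Price, and E.~D. Demaine. A pseudopolynomial algorithm for Alexandrov's theorem. In \emph{Algorithms and data structures}, Lecture Notes in Comput. Sci. 5664, 435--446. Springer, 2009.

\bibitem{LLR} F.~Luo, Y.~Luo, and Z.~Rao. A rigidity theorem for convex sets in hyperbolic 3-space. arXiv:2602.23558, 2026.

\bibitem{MN} E.~Milman and J.~Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Ann. of Math.}, 195:89--206, 2022.

\bibitem{MX} E.~Milman and B.~Xu. Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable. Preprint, 2025.

\bibitem{Nir} L.~Nirenberg. The Weyl and Minkowski problems in differential geometry in the large. \emph{Comm. Pure Appl. Math.}, 6:337--394, 1953.

\bibitem{Pog} A.~V. Pogorelov. \emph{Extrinsic geometry of convex surfaces}. American Mathematical Society, 1973.

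\bibitem{Pro} R.~Prosanov. Ideal polyhedral surfaces in Fuchsian manifolds. \emph{Geom. Dedicata}, 206:151--179, 2020. arXiv:1804.05893.

\bibitem{Rau} H.~Raufi. Log concavity for matrix-valued functions and a matrix-valued Pr\'ekopa theorem. arXiv:1311.7343, 2013.

\bibitem{Roc} R.~T. Rockafellar. \emph{Convex analysis}. Princeton University Press, 1970.

\bibitem{Spr} B.~Springborn. Ideal hyperbolic polyhedra and discrete uniformization. \emph{Discrete Comput. Geom.}, 64:63--108, 2020.

\bibitem{Vil} C.~Villani. \emph{Topics in optimal transportation}. American Mathematical Society, 2003.

\bibitem{Win} M.~Winter. Rigidity, tensegrity, and reconstruction of polytopes under metric constraints. \emph{Int. Math. Res. Not.}, 2024(9):7721--7747, 2024.

\end{thebibliography}
\end{document}
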